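# Independent Set and Vertex Cover Are Hard to Approximate on Average for Polynomial Calculus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that polynomial calculus over any field needs degree Ω(n/(d log d)) to refute that a random graph of average degree d has an independent set of size (1−ε)n, or equivalently a vertex cover of size εn. This is optimal up to the logarithmic factor. For constant d it yields strongly exponential size lower bounds, which extend to resolution over parities. The same method gives a degree lower bound n^{1−O(1/Δ)} for the dense linear ordering principle with Δ candidate midpoints per pair, which is optimal up to the constant in the exponent.

## 1 Introduction

Finding a largest independent set and finding a smallest vertex cover are equivalent NP-hard problems [Kar72]. In a random graph of large average degree d, the optimum is well understood. Almost surely no independent set has more than (2 ln d/d)n vertices, so every vertex cover contains nearly all vertices. An algorithm that is to establish such a bound for a given graph must, however, produce a proof of it. Lower bounds for proof systems therefore give unconditional limits on whole families of algorithms, including approximation algorithms.

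### 1.1 Previous Work

Chvátal [Chv77] proved exponential lower bounds on random graphs for a class of recursive procedures for independent set. Beame, Impagliazzo and Sabharwal [BIS07] did so for resolution, under several encodings of the size constraint, and also treated approximation. On the algebraic side, De Loera et al. [DLMO09] determined the Nullstellensatz degree of the characteristic-zero encoding in which the size constraint is a single linear equation.

Degree lower bounds for polynomial calculus usually rest on the pseudo-reduction operators of Razborov [Raz98] and the method of Alekhnovich and Razborov [AR03]. That method was applied to the graph ordering principle by Galesi and Lauria [GL10], generalized by Mikša and Nordström [MN15], and abstracted by Filmus [Fil19].

Conneryd, de Rezende, Nordström, Pang and Risse [CdRNPR23] used it to prove linear degree lower bounds for colouring sparse random graphs. They left open two further problems:

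- polynomial calculus size lower bounds for independent set and vertex cover in the spirit of [BIS07];
- degree lower bounds for bounded-degree variants of the dense linear ordering principle of Atserias and Dalmau [AD08].

More recently, Pang [Pan26] showed that for constant-width formulas, linear polynomial calculus degree implies exponential size in resolution over parities.

### 1.2 Our Contribution

We resolve both problems.

**Theorem 1.1 (informal).** Fix ε > 0 and let G be a random graph of average degree d. Almost surely, for every k ≤ (1−ε)n, polynomial calculus over any field needs degree Ω(n/(d log 2d)) to refute that G has an independent set of size k. For constant d, refutations have size exp(Ω(n)), also in resolution over parities.

Thus short proofs in these systems cannot approximate vertex cover within any constant factor.

**Theorem 1.2 (informal).** Give each pair among n points Δ ≥ 30 random candidate midpoints. Almost surely, polynomial calculus over any field needs degree Ω(n^{1−6/(Δ+6)}) to refute that the points can be linearly ordered so that every pair has one of its candidates in between.

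Appendix B gives nearly matching upper bounds for both theorems.

The scope of these results should be stated plainly. The more important goal suggested by [CdRNPR23] is an average-case colouring lower bound in a much stronger system, such as bounded-depth Frege or cutting planes. We do not achieve that here, and we do not claim that our theorems outweigh the colouring lower bound itself.

### 1.3 Discussion of Proof Techniques

We attach to each variable a small set of *sites*, and order monomials by the number of sites they mention. A set of sites can be *eliminated* from a subsystem if some linear operator removes those sites, together with their constraints, without increasing any monomial. If small subsystems can always be dismantled in this way, a pseudo-reduction operator exists. The closure of a monomial is simply the largest small set at which dismantling gets stuck. This is a repackaging of the method of [AR03, MN15, Fil19, CdRNPR23].

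For independent set the sites are intervals of vertices, and we ask for a fixed number of vertices from each interval. Restricting to such blocks is an idea from [BIS07]. An interval that meets few edges of a subsystem is eliminated by assigning constants, much as a pigeon is in [MN15].

For dense orders, constants do not suffice, because a midpoint has to follow the two points it separates. Placing a candidate next to one endpoint satisfies the constraint but can increase monomials. We use an alternating sum of such placements, in which the harmful terms cancel. The cancellation is an instance of what [AR03] call immunity.

### 1.4 Outline of This Paper

Section 2 contains preliminaries and Section 3 the general framework. Sections 4 and 5 prove the two lower bounds, and Section 6 concludes. Probability estimates and upper bounds are in the appendices.

## 2 Preliminaries

We write log for the base-2 logarithm and a.a.s. for "with probability tending to 1". The Erdős–Rényi model with edge probability d/n is G(n, d/n), and the uniform d-regular model is G_{n,d}.

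### 2.1 Proof Complexity

Fix a field F. All polynomials are taken modulo the Boolean axioms, so they are multilinear and can be identified with functions on the Boolean cube.

A *polynomial calculus* (PC) refutation of a set of polynomials derives 1 by taking linear combinations and multiplying by variables. Its *degree* is the largest degree of a line, and its *size* is the total number of monomials. *Polynomial calculus resolution* (PCR) also has a variable for each negated literal. A clause is represented by the polynomial that equals 1 exactly when the clause is false.

We use two relations between degree and size.

**Theorem 2.1 ([IPS99, ABRW02]).** If a system of degree w in M variables requires PC degree D ≥ w, then its PC and PCR refutations have size exp(Ω((D−w)²/M)).

The lines of the system Res(PC_r/F_p) are disjunctions of polynomial equations of degree at most r over F_p. The case p = 2, r = 1 is resolution over parities.

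**Theorem 2.2 ([Pan26, Theorem 1.1]).** Let p be prime, and let a CNF formula have M variables and width w. Suppose it has no PC refutation over F_p of degree D, where D ≥ max{32(p−1)²r, 8w}. Then the number S of lines in any Res(PC_r/F_p) refutation satisfies

ln S ≥ (D/(32p²r)) · (D/(16M))^{(p−1)r}.

### 2.2 The Formulas

Let G be a graph on [n]. Every encoding of "G has an independent set of size k" has variables x_v and a clause ¬x_u ∨ ¬x_v for each edge uv. We consider two standard ways of stating the size constraint.

- The *counting encoding* has variables y_{v,j} for 0 ≤ v ≤ n and 0 ≤ j ≤ k. It contains the unit clauses y_{v,0}, ¬y_{0,j} for j ≥ 1, and y_{n,k}. For v, j ≥ 1 it contains the clauses expressing

  y_{v,j} ↔ y_{v−1,j} ∨ (x_v ∧ y_{v−1,j−1}).

- The *mapping encoding* has variables q_{j,v} for j ∈ [k] and v ∈ [n]. It contains the clauses ⋁_v q_{j,v} and ¬q_{j,v} ∨ x_v. It also contains ¬q_{j,v} ∨ ¬q_{j′,v} for j ≠ j′ and ¬q_{j,v} ∨ ¬q_{j,v′} for v ≠ v′. When measuring degree, we replace each long clause by Σ_v q_{j,v} − 1.

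Reading ¬x_v as "v is in the cover", the same formulas say that G has a vertex cover of size at most n − k.

For dense orders, let M assign to each unordered pair {u,v} ⊆ [n] a list M(u,v) ⊆ [n]∖{u,v} of Δ *candidates*. The formula DLO(M) has variables x_{uv} for u ≠ v, and y_{uvz} for z ∈ M(u,v). Its clauses are:

- the *order axioms* x_{uv} ∨ x_{vu}, ¬x_{uv} ∨ ¬x_{vu} and ¬x_{uv} ∨ ¬x_{vw} ∨ ¬x_{wu};
- the *density axioms* ¬x_{uv} ∨ ⋁_{z∈M(u,v)} y_{uvz};
- the clauses ¬y_{uvz} ∨ x_{uz} and ¬y_{uvz} ∨ x_{zv}.

The formula is unsatisfiable, since a finite linear order has two consecutive points. It is the principle of [AD08] restricted to a bipartite graph of left degree Δ between pairs and points.

### 2.3 Algebra Background

Fix a total order ≺ on multilinear monomials. It need not respect multiplication. A monomial is *reducible* modulo an ideal I if it is the largest monomial of some element of I, and *irreducible* otherwise.

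By Gaussian elimination, every polynomial is congruent modulo I to a unique linear combination of irreducible monomials, called its *reduction*. Reduction is linear, and the reduction of a monomial m contains only monomials m′ ⪯ m.

We also use the Boolean Nullstellensatz: a polynomial belongs to the ideal generated by a set of polynomials if and only if it vanishes on all their common Boolean roots.

## 3 Polynomial Calculus Lower Bounds: The General Framework

Let V be a finite, linearly ordered set of *sites*. Each variable x *mentions* a nonempty set V(x) ⊆ V. A monomial or polynomial f mentions the union V(f) of the sets of its variables. Order monomials first by |V(m)|, then lexicographically by V(m), and then arbitrarily.

Let P be a set of axioms. Each axiom p has a nonempty *support*, which is a set of sites containing V(p). For U ⊆ V, let ⟨U⟩ be the ideal generated by the axioms whose support lies in U, and let R_U denote reduction modulo ⟨U⟩. Note that ⟨∅⟩ = {0}.

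**Definition 3.1 (Elimination).** A nonempty set Y ⊆ U is *eliminable from U* if there is a linear operator Φ on polynomials such that:

1. Φ(⟨U⟩) ⊆ ⟨U∖Y⟩;
2. Φ(m) = m for every monomial m that mentions no site of Y;
3. for every other monomial m, all monomials of Φ(m) are smaller than m.

**Definition 3.2 (Elimination scheme).** Suppose each U ⊆ V is assigned a family E(U) of sets eliminable from U. For A ⊆ U, call U *A-stuck* if every member of E(U) meets A. We call E an *(ℓ,K)-scheme*, where K ≥ 1, if the following two conditions hold.

- *Heredity:* if Y ∈ E(U) and U′ ⊆ U meets Y, then some subset of Y belongs to E(U′).
- *Expansion:* every A-stuck set U with |U| ≤ ℓ satisfies |U| ≤ K|A|.

The next theorem allows a substitution, so that one scheme can serve several encodings.

**Theorem 3.3.** Let P have an (ℓ,K)-scheme and put D = ⌊ℓ/(2K)⌋. Let Q be a polynomial system. Let σ map each variable of Q to a {0,1}-valued polynomial that mentions at most κ sites. Suppose that for every q ∈ Q there is a set A with

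|A| ≤ D, V(σ(q)) ⊆ A and σ(q) ∈ ⟨A⟩.

Then every PC refutation of Q has degree greater than D/κ − 1.

We begin with the closure.

**Lemma 3.4 (Closure).** Let |A| ≤ D. Among the A-stuck sets of size at most ℓ there is one, denoted Cl(A), that contains all the others. It has size at most K|A| ≤ ℓ/2. Moreover, if A′ ⊆ Cl(A) and |A′| ≤ D, then Cl(A′) ⊆ Cl(A).

*Proof.* The set A is itself A-stuck.

Let U₁ and U₂ be A-stuck sets of size at most ℓ. By expansion each has size at most ℓ/2, so their union has size at most ℓ. Any Y ∈ E(U₁ ∪ U₂) meets some U_i. By heredity Y has a subset in E(U_i), and that subset meets A. Hence the union is A-stuck. This proves that Cl(A) exists, and expansion bounds its size.

For the last claim, put U = Cl(A) ∪ Cl(A′), so that |U| ≤ ℓ. Let Y ∈ E(U). If Y meets Cl(A′), then by heredity it meets A′ ⊆ Cl(A). So Y meets Cl(A) in every case, and by heredity it meets A. Thus U is A-stuck, and U ⊆ Cl(A). ∎

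For a monomial m that mentions at most D sites, write Cl(m) = Cl(V(m)).

**Lemma 3.5 (Reducibility).** Suppose Cl(m) ⊆ U and |U| ≤ ℓ. If m is reducible modulo ⟨U⟩, then it is reducible modulo ⟨Cl(m)⟩.

*Proof.* We use induction on |U|, and may assume U ≠ Cl(m). Then U is not V(m)-stuck, so some Y ∈ E(U) avoids V(m). By heredity Y also avoids Cl(m).

Let f ∈ ⟨U⟩ have largest monomial m, and let Φ eliminate Y. The operator Φ fixes m. It sends every other monomial of f to a combination of monomials smaller than m. Therefore Φ(f) ∈ ⟨U∖Y⟩ has largest monomial m, and the induction hypothesis applies to U∖Y. ∎

Define R(m) = R_{Cl(m)}(m) for monomials that mention at most D sites, and extend R linearly.

**Lemma 3.6.** Every monomial m′ of R(m) satisfies |V(m′)| ≤ |V(m)| and V(m′) ⊆ Cl(m). Moreover, R(m) = R_U(m) whenever Cl(m) ⊆ U and |U| ≤ ℓ.

*Proof.* The first inequality holds because m′ ⪯ m.

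Set to zero every variable that mentions a site outside Cl(m). This substitution fixes m and preserves ⟨Cl(m)⟩, and it can only delete terms from R(m). By uniqueness of the reduction it deletes none. Hence V(m′) ⊆ Cl(m).

Lemma 3.4 now gives Cl(m′) ⊆ Cl(m). Since m′ is irreducible modulo ⟨Cl(m)⟩, it is irreducible modulo the smaller ideal ⟨Cl(m′)⟩. By Lemma 3.5 it is irreducible modulo ⟨U⟩. As m − R(m) ∈ ⟨U⟩, uniqueness gives R(m) = R_U(m). ∎

*Proof of Theorem 3.3.* We establish three properties of R.

First, Cl(∅) = ∅ by expansion, so R(1) = 1.

Second, let q ∈ Q and take A as in the hypothesis. Every monomial of σ(q) has its closure inside Cl(A). Lemma 3.6 gives R(σ(q)) = R_{Cl(A)}(σ(q)) = 0.

Third, let g and m be monomials with |V(g)| + |V(m)| ≤ D, and put U = Cl(V(g) ∪ V(m)). For each monomial m′ of R(m), the product gm′ mentions at most D sites, all of them in U. Lemmas 3.4 and 3.6 then give

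R(g·R(m)) = R_U(g·R_U(m)) = R_U(gm) = R(gm).

Now suppose Q has a refutation of degree at most D/κ − 1. The substitution σ respects the Boolean axioms, because its values are {0,1}-valued. For each line f, every monomial of σ(f) mentions at most D − κ sites.

We show by induction that R(σ(f)) = 0 for every line f. For axioms this is the second property, and for linear combinations it follows from linearity. For multiplication by a variable z, the third property gives

R(σ(z)σ(f)) = R(σ(z)·R(σ(f))) = 0.

The last line is 1, which contradicts the first property. ∎

**Remark 3.7.** The field matters only for the existence of Φ. The colouring substitution of [CdRNPR23] and the constant assignments used below work over every field. Averaging over the solutions of a parity constraint, most of whose variables occur nowhere else in the subsystem, gives an elimination operator when the characteristic is not 2.

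## 4 A Lower Bound for Independent Set and Vertex Cover

Fix integers b > t ≥ 0, and put s = b − t and N = ⌊n/b⌋. Let B₁, …, B_N be the first N consecutive intervals of length b in [n]. We call them *blocks*. For U ⊆ [N], let B(U) be the union of the blocks indexed by U.

**Definition 4.1 (Block sparsity).** A graph G is *(b,t,ℓ)-sparse* if, for every U ⊆ [N] with |U| ≤ ℓ, the set B(U) spans at most (t+1)|U|/4 edges.

**Theorem 4.2 (Main theorem).** Let G be (b,t,ℓ)-sparse with ℓ ≥ 8, and let k ≤ sN. Over any field, PC refutations of the counting and mapping encodings have degree at least ⌊ℓ/4⌋.

*Proof.* The sites are the indices i ∈ [N]. The variable x_v with v ∈ B_i mentions the site i. The system P contains two kinds of axioms.

- For every edge uv within B([N]), it contains x_u x_v. The support consists of the one or two blocks containing u and v.
- For every block i, it contains the indicator polynomial of the event that B_i does not have exactly s true variables. The support is {i}.

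*Elimination.* For i ∈ U, call a vertex of B_i *exposed* if it has a neighbour in B(U). Let E(U) consist of the singletons {i} ⊆ U for which at most t vertices of B_i are exposed.

For such an i, let Φ set s unexposed vertices of B_i to 1 and the rest of B_i to 0. This satisfies the block axiom for i. It also satisfies every edge axiom that involves B_i and has support in U. All other axioms with support in U are unchanged. A monomial that mentions i is sent to zero or to a monomial with fewer sites. So {i} is eliminable.

*Heredity.* Shrinking U cannot create exposed vertices.

*Expansion.* Let U be A-stuck with |U| ≤ ℓ. Every block in U∖A has at least t+1 exposed vertices, and each edge within B(U) exposes at most two vertices. Hence

(t+1)|U∖A|/2 ≤ (t+1)|U|/4,

which gives |U| ≤ 2|A|. So E is an (ℓ,2)-scheme, and D = ⌊ℓ/4⌋ ≥ 2.

*Substitution.* Let σ fix x_v for v ≤ bN, and set x_v = 0 for v > bN.

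For the counting encoding and v ∈ B_i, let σ(y_{v,j}) be the truth value of

s(i−1) + |{u ∈ B_i : u ≤ v, x_u = 1}| ≥ j.

Let σ(y_{0,j}) be 1 exactly when j = 0, and let σ(y_{v,j}) = 1 for v > bN.

For the mapping encoding, write j = s(i−1) + r with 1 ≤ r ≤ s. Let σ(q_{j,v}) be 1 exactly when v is the r-th true vertex of B_i.

Each substituted variable mentions at most one site, and each substituted axiom involves at most two blocks. Such an axiom vanishes whenever those blocks have exactly s true vertices each and span no edge between true vertices. By the Boolean Nullstellensatz it lies in the ideal of those blocks. Theorem 3.3 with κ = 1 completes the proof. ∎

Random graphs have the required sparsity. The following lemma is proved in Appendix A.

**Lemma 4.3 (Sparsity).** Let d ≥ 1 and τ = (t+1)/4 ≥ 2, and put

λ = e·b·d/τ and ℓ = N·λ^{−1}(2eλ)^{−1/(τ−1)}.

A graph from G(n, d/n) is (b,t,ℓ)-sparse with probability 1 − O(1/ℓ). The same holds for G_{n,d} when d is constant.

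**Corollary 4.4.** Fix ε, δ ∈ (0,1). Sample G from G(n, d/n) with d ≥ 1, or from G_{n,d} with d constant. A.a.s. the following hold for both encodings and all k ≤ (1−ε)n.

1. If d = o(n/log n), then PC over any field requires degree Ω(n/(d log 2d)).
2. If d ≤ √n, then PC and PCR over any field require size exp(Ω(n/d^{2+δ})).
3. If d is constant, then Res(PC_r/F_p) requires size exp(Ω(n)) for all fixed r and primes p.

*Proof.* Take t = ⌊εb/2⌋. Then τ ≥ εb/8 and λ ≤ 8ed/ε. For the values of b chosen below and large n, we also have sN ≥ (1−ε)n.

For item 1, let b = ⌈(16/ε)·log(16e²d/ε)⌉. Then τ − 1 ≥ log(2eλ), and so

ℓ ≥ N/(2λ) = Ω(n/(d log 2d)).

This tends to infinity, so Lemma 4.3 and Theorem 4.2 apply.

For items 2 and 3, choose a constant b with τ ≥ 1 + 2/δ. Then ℓ = Ω(n/d^{1+δ/2}).

The encodings have too many variables for a direct use of Theorems 2.1 and 2.2, so we first reduce their number. Fix every variable whose image under σ is constant, and identify variables that have the same image. There are only constantly many Boolean functions on a block. The resulting formula therefore has O(n) variables and constant width.

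The substitution σ is still defined on this formula, so the proof of Theorem 4.2 shows that it requires degree Ω(ℓ). Fixing and identifying variables does not increase PCR size, and it increases Res(PC_r/F_p) size by at most a polynomial factor. Theorem 2.1 now gives item 2, and Theorem 2.2 gives item 3. ∎

## 5 A Lower Bound for the Dense Linear Ordering Principle

Choose the lists M(u,v) independently and uniformly at random. The *span* of a pair {u,v} is the set {u,v} ∪ M(u,v). Let h(U) be the number of pairs whose span lies in U. The following lemma is proved in Appendix A.

**Lemma 5.1 (Sparsity).** There is an absolute constant c > 0 such that the following holds for Δ ≥ 30. A.a.s., every set U of size at most ℓ = c·n^{1−6/(Δ+6)} satisfies

h(U) ≤ 3|U|/(2(Δ+6)).

**Theorem 5.2.** Let 30 ≤ Δ ≤ √n. A.a.s., PC refutations of DLO(M) over any field have degree Ω(n^{1−6/(Δ+6)}). In particular, the degree is Ω(n) when Δ ≥ log n.

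*Proof.* The sites are the points of [n], and x_{uv} mentions u and v. The system P contains the order axioms, each supported on the points it mentions. For every ordered pair (u,v), it also contains

x_{uv} · ∏_{z∈M(u,v)} (1 − x_{uz}x_{zv}),

supported on the span of {u,v}.

For z ∈ U, let deg_U(z) be the number of pairs whose span lies in U and contains z. The family E(U) has two kinds of members:

- (a) singletons {z} with deg_U(z) = 0;
- (b) triples Y ⊆ M(u,v), where the span of {u,v} lies in U and every z ∈ Y has deg_U(z) = 1.

*Elimination of type (a).* Place z below all other points, by setting x_{zw} = 1 and x_{wz} = 0 for every w ≠ z. This satisfies all axioms with support in U that involve z. It also removes the site z from every monomial.

*Elimination of type (b).* For J ⊆ Y we define a substitution ρ_J. It places the points of J immediately next to u, on the side facing v, and places the points of Y∖J below everything else. Precisely:

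- For z ∈ J and w ∉ Y ∪ {u}, it sends x_{zw} to x_{uw} and x_{wz} to x_{wu}.
- For z ∈ J, it sends x_{uz} to x_{uv} and x_{zu} to x_{vu}.
- For z ∈ Y∖J and w ∉ Y∖J, it sets x_{zw} = 1 and x_{wz} = 0.
- Two points that are both in J, or both in Y∖J, are ordered by their indices.

Now define

Φ = Σ_{∅≠J⊆Y} (−1)^{|J|+1} ρ_J.

We check the three conditions of Definition 3.1.

Take an assignment that satisfies the axioms supported in U∖Y. It defines a linear order on U∖Y. If J ≠ ∅, then ρ_J extends this to a linear order on U in which some candidate lies between u and v. No other span inside U meets Y, so all axioms supported in U are satisfied. By the Boolean Nullstellensatz, ρ_J(⟨U⟩) ⊆ ⟨U∖Y⟩. This proves condition 1.

The coefficients in Φ sum to 1, which proves condition 2.

For condition 3, suppose first that m mentions all three points of Y. Then each ρ_J(m) mentions only sites in (V(m)∖Y) ∪ {u,v}, and this set is smaller than V(m).

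Otherwise m mentions some point of Y but omits another point z ∈ Y. Then ρ_J(m) does not depend on whether z ∈ J. The alternating sum over all J ⊆ Y therefore vanishes, which means that Φ(m) = ρ_∅(m). This mentions only sites in V(m)∖Y, so condition 3 holds in this case as well.

*Heredity.* A singleton of type (a) remains of type (a) in any smaller set that contains it. Let Y be of type (b), and let U′ ⊆ U meet Y. If U′ contains the span of {u,v}, then Y ∈ E(U′). If not, every point of Y ∩ U′ forms a singleton of type (a) in U′.

*Expansion.* Let U be A-stuck with |U| ≤ ℓ, and put Z = U∖A. Every point of Z has degree at least 1. Each span inside U contains at most four points of Z of degree 1: the two endpoints and at most two candidates. Hence

2|Z| ≤ Σ_{z∈Z} deg_U(z) + |{z ∈ Z : deg_U(z) = 1}| ≤ (Δ+2)h(U) + 4h(U).

By Lemma 5.1 the right-hand side is at most 3|U|/2. It follows that |U| ≤ 4|A|, so E is an (ℓ,4)-scheme.

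*Substitution.* Let σ fix the variables x_{uv} and send y_{uvz} to x_{uz}x_{zv}. Each axiom of DLO(M) becomes either zero or an axiom of P. Every support has size at most Δ + 2, which is at most ⌊ℓ/8⌋ for large n. Theorem 3.3 with κ = 3 gives degree Ω(ℓ). ∎

## 6 Concluding Remarks

We have determined, up to a logarithmic factor, the degree needed to refute independent sets of linear size in random graphs under the counting encoding. We have also determined, up to the constant in the exponent, the degree of the dense linear ordering principle with random lists of constant size.

The first lower bound exploits the inability of polynomial calculus to count. This is why it persists up to size (1−ε)n, although a linear program already refutes sizes substantially above n/2 in these graphs. The argument therefore says nothing about cutting planes or other systems that can add up inequalities.

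Three quantitative questions remain.

- For growing d, our size bound exp(n/d^{2+δ}) is weaker than the degree bound suggests. Can the exponent be raised to n/d^{1+δ}?
- Does the dense linear ordering principle require linear degree when density is demanded only for the edges of a bounded-degree graph on the points?
- Can the framework give linear degree for perfect matching on random regular graphs? The obstacle is that in a tree a matching can only be changed along a path that reaches the boundary, so we do not see an elimination operator.

## Appendix A Random Instances Are Sparse

*Proof of Lemma 4.3.* In G(n, d/n), any m given pairs are all edges with probability at most (2d/n)^m. In the configuration model the same bound holds for m ≤ dn/4, which covers all values of m used below. For constant d, conditioning on a simple graph changes probabilities by at most a constant factor.

Fix u ≤ ℓ, and put x = u/N and m = ⌊τu⌋ + 1. Note that λx ≤ 1. The probability that some u blocks span at least m edges is at most

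(eN/u)^u · (e(bu)²/(2m))^m · (2d/n)^m ≤ (e/x)^u (λx)^m ≤ (eλ(λx)^{τ−1})^u.

By the choice of ℓ, the last expression equals ((u/ℓ)^{τ−1}/2)^u. Since τ ≥ 2, this is at most (u/(2ℓ))^u. The sum over 1 ≤ u ≤ ℓ is at most 2/ℓ. ∎

*Proof of Lemma 5.1.* Put γ = 3/(2(Δ+6)). Then Δγ ≥ 5/4 and (e/(2γ))^γ ≤ e^{1/2}. Define c by e^{3/2}c^{1/4} = 1/2, so that ℓ = c·n^{1−4γ}.

Fix u ≤ ℓ, and put x = u/n and m = ⌊γu⌋ + 1. A given list lies inside a given u-set with probability at most x^Δ. Hence the probability that some u-set has h(U) ≥ m is at most

(e/x)^u · (e·u²·x^Δ/(2m))^m ≤ (e/x)^u β^m, where β = e·n·x^Δ/(2γ).

We have

(e/x)β^γ ≤ e^{3/2} x^{1/4} n^γ = (u/ℓ)^{1/4}/2.

In particular β < 1, so the probability is at most ((u/ℓ)^{1/4}/2)^u. The sum over 1 ≤ u ≤ ℓ is O(ℓ^{−1/4}). ∎

## Appendix B Upper Bounds

We use the game description of resolution width [AD08]. Suppose a prover who queries and forgets variables, and remembers at most w values at a time, can force a falsified clause. Then the formula has resolution width O(w), and hence PC degree O(w).

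**Proposition B.1.** Fix α ∈ (0,1) and let 60/α² ≤ d ≤ n/log² n. For G sampled from G(n, d/n) and k ≥ αn, the counting encoding a.a.s. has PC refutations of degree O(n/d).

*Proof.* Split [n] into intervals of length at most h = ⌈30n/(α²d)⌉. Put r = ⌈αh/2⌉. A given interval contains an independent set of size r with probability at most

2^h · exp(−(d/n)·r(r−1)/2) ≤ e^{−2h}

for large n. So a.a.s. no interval does.

The prover starts from y_{n,k} and always remembers one true variable y_{v,j}. If y_{v−1,j} is true, she moves to it. Otherwise x_v and y_{v−1,j−1} are true, and she moves to the latter. She also remembers the true variables x_v found in the current interval.

If she finds r of them, they violate an edge clause. If this never happens, then j decreases in total by at most (n/h + 1)(r−1) < αn. She then reaches a true variable y_{0,j} with j ≥ 1, which falsifies a unit clause. ∎

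**Proposition B.2.** For constant Δ, the formula DLO(M) a.a.s. has PC refutations of degree O(a), where a = ⌈(16(4n)^Δ ln n)^{1/(Δ+1)}⌉.

*Proof.* Fix a linear order on [a]. At least a²/8 pairs are within distance a/2 in this order. For each such pair, with probability at least (a/(4n))^Δ, its list lies in [a] and contains no point between the pair. These events are independent. Hence the order has no such bad pair with probability at most

exp(−(a²/8)(a/(4n))^Δ) ≤ n^{−2a}.

By a union bound, a.a.s. every order on [a] has a bad pair.

The prover sorts [a] by insertion and remembers only the relations between consecutive points. If an answer ever disagrees with this chain, she walks along the chain to a falsified order axiom, using constant extra memory. She then queries the density axiom of a bad pair and the two relations implied by its true witness variable. One of these relations disagrees with the chain. ∎
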